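\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\newcommand{\heis}{\mathbb{H}}
\newcommand{\hor}{\nabla_{\mathbb{H}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[The full gradient in the Heisenberg group]{On the full gradient of $p$-harmonic functions in the Heisenberg group: continuity, and the threshold $p=3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $p$-harmonic functions in the Heisenberg group $\heis^1$ are of class $C^1$ in the Euclidean sense for every $1<p<\infty$. For $p<3$ the full gradient is locally H\"older continuous. For $p\geq3$ it has a logarithmic modulus of continuity, and we construct a $p$-harmonic function that is not $C^{1,\alpha}$ for any $\alpha>0$.
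\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We determine the values of $p$ for which the classical $C^{1,\alpha}$ theorem for the $p$-Laplacian holds, for the full gradient, in the first Heisenberg group. Points of $\heis=\heis^1$ are written $x=(z,t)$ with $z=(x_1,x_2)$. The group law and the left-invariant vector fields are
\[
x*x'=\Big(z+z',\,t+t'+\tfrac12(x_1x_2'-x_2x_1')\Big),\qquad
X_1=\partial_{x_1}-\tfrac{x_2}{2}\partial_t,\quad X_2=\partial_{x_2}+\tfrac{x_1}{2}\partial_t,\quad T=\partial_t,
\]
so that $[X_1,X_2]=T$. Put $\hor u=(X_1u,X_2u)$. A function with $u,\hor u\in L^p_{\rm loc}(\Omega)$ is $p$-harmonic if it is a weak solution of
\begin{equation}\label{deg}
\sum_{i=1}^2X_i\big(|\hor u|^{p-2}X_iu\big)=0\quad\text{in }\Omega .
\end{equation}
Our results are the following.

\begin{Teo}\label{main}
Let $1<p<\infty$ and let $u$ be $p$-harmonic in $\Omega\subset\heis$. Then $u\in C^1(\Omega)$ in the Euclidean sense. There are $C,\alpha>0$, depending only on $p$, such that for concentric balls with $B_{2R}\Subset\Omega$ and $r\le R/2$,
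\begin{equation}\label{modulus}
\osc_{B_r}Tu\le \frac CR\,\|\hor u\|_{L^\infty(B_{2R})}\times
\begin{cases}(r/R)^\alpha&\text{if }1<p<3,\\[2pt] \big(\log (R/r)\big)^{-\alpha}&\text{if }p\ge3.\end{cases}
\end{equation}
In particular, for $p<3$ the Euclidean gradient of $u$ is locally H\"older continuous.
\end{Teo}

\begin{Teo}\label{counter}
Let $p\geq3$. There is a $p$-harmonic function $u$ near the origin, with $Tu>0$, such that
\[
\lim_{r\to0}r^{-\alpha}\osc_{B_r}Tu=\infty\qquad\text{for every }\alpha>0 .
\]
Moreover, if $p>3$, the logarithmic estimate in \eqref{modulus} is false for $\alpha$ sufficiently large.
\end{Teo}

Here $B_r=\{|z|<r,\ |t|<r^2\}$ and $B_r(x)=x*B_r$. These are the balls of a left-invariant distance $d$ equivalent to the Carnot--Carath\'eodory distance. As usual, we prove estimates independent of $\delta>0$ for
\begin{equation}\label{nondeg}
\sum_{i=1}^2X_i\big((\delta^2+|\hor u|^2)^{\frac{p-2}2}X_iu\big)=0
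\end{equation}
and then let $\delta\to0$.

The case $p=2$ is H\"ormander's theorem \cite{H}, and we assume $p\ne2$ from now on. For fixed $\delta>0$, regularity of the full gradient is due to Capogna \cite{C}, Manfredi and Mingione \cite{MM}, and Mingione, Zatorska-Goldstein and Zhong \cite{MZZ}; see \cite{Rbook} for all $p$. Those estimates degenerate with $\delta$.

For \eqref{deg} the known continuity results concern the \emph{horizontal} gradient. Its H\"older continuity was proved by Domokos and Manfredi \cite{DM} for $p$ near $2$, by Zhong \cite{Z} for $p\ge2$, and by Mukherjee and Zhong \cite{MZ} for $p<2$. Ricciotti \cite{R} gave a different proof in $\heis^1$ for $p>4$. There are extensions to contact manifolds \cite{CCLO} and to vector fields of step two \cite{CM}. The main obstacle in these works is $Tu$, which has the homogeneity of a second derivative. It is controlled there by integral estimates: $Tu\in L^p_{\rm loc}$ for $p<4$ (Domokos \cite{D}), and $|\hor u|^{p-2}|Tu|^q\in L^1_{\rm loc}$ for all large $q$ (Zhong \cite{Z}). To our knowledge the continuity of $Tu$ was not known for any $p\neq2$. Fogagnolo and Pinamonti \cite{FP} raised the question whether $Tu\neq0$ is enough for smoothness. Theorem \ref{counter} shows that it is not.

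The role of $p=3$ can be seen on the function $t+\frac12x_1x_2$, which is $p$-harmonic for every $p$. Its horizontal gradient $(0,x_1)$ vanishes on a whole plane, and the linearized equation has the weight $|x_1|^{p-2}$. When $p\geq3$ this linear equation does not connect the two sides of the plane. A small difference between the values of $Tu$ on the two sides is then removed only by nonlinear effects, and very slowly.

The proof of Theorem \ref{main} rests on an ascent principle (Proposition \ref{ascent}): from a point where $Tu\ne0$ one can move to a nearby point where $|\hor u|$ is not small, while hardly changing $Tu$. It combines two inequalities. The first is of Hardy type. It is related to the weighted estimates of \cite{Z} and to those of Damascelli and Sciunzi \cite{DS} for $-\Delta_pu=f>0$, with $Tu$ in the role of $f$. The second is a Caccioppoli inequality in which both sides are restricted to a band $\{a<Tu<b\}$. It comes from integrating by parts first in $T$ and then horizontally, a device used in \cite{R} for another term. When $Tu$ is very small compared with $\hor u$ we also use the theory of $p$-harmonic functions in the plane \cite{BI,IM}. We make no claim about $\heis^n$ for $n\geq2$.

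\section{Preliminaries}

\subsection{The $p$-Laplace Equation}
We write $\nabla$ for $\hor$, and $D$ for the gradient in $z$. For $Y=(Y_1,Y_2)$ and $Z=(Z_1,Z_2)$ put
\[
\dv Y=X_1Y_1+X_2Y_2,\quad \curl Y=X_1Y_2-X_2Y_1,\quad Y^\perp=(-Y_2,Y_1),\quad Y\wedge Z=Y_1Z_2-Y_2Z_1 .
\]
Then $\curl\nabla f=Tf$ and $\dv Y^\perp=-\curl Y$. Let $S(\xi)=(\delta^2+|\xi|^2)^{(p-2)/2}\xi$. For a solution of \eqref{nondeg} we set
\begin{gather*}
F=\nabla u,\qquad w=Tu,\qquad H_{ij}=X_iX_ju,\qquad g=(\delta^2+|F|^2)^{1/2},\\
A=I+(p-2)\frac{F\otimes F}{g^2},\qquad d\mu=g^{p-2}\,dx .
\end{gather*}
The eigenvalues of $A$ lie between $1$ and $p-1$. We have $w=H_{12}-H_{21}$, so $|w|\le2|H|$, and also $|\nabla g|\le|H|$. Since $TF=\nabla w$,
\begin{equation}\label{eqw}
T\big(S(F)\big)=g^{p-2}A\nabla w,\qquad \dv\big(g^{p-2}A\nabla w\big)=0 .
\end{equation}
The letter $v$ always denotes a function of the form $\text{const}\pm w$. It solves the same linear equation.

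We call $u$ \emph{normalized} if it solves \eqref{nondeg} in $B_2$ for some $\delta>0$ and $g\le1$ in $B_2$. Left translations, the dilations $(z,t)\mapsto(rz,r^2t)$ and multiplication by constants preserve the family \eqref{nondeg}, changing only $\delta$. Unless stated otherwise, positive constants $c,C$ depend only on $p$.

\subsection{Previous Results}
We use the following facts.

\smallskip
(a) \cite{Z,MZ} There is $\alpha_0=\alpha_0(p)\in(0,1)$ such that, for all $\delta\geq0$, solutions in $B_R$ satisfy
\begin{equation}\label{known}
\sup_{B_{R/2}}g\le C\Big(\frac1{|B_R|}\int_{B_R}g^p\Big)^{1/p},\qquad
\osc_{B_r}F\le C\Big(\frac rR\Big)^{\alpha_0}\sup_{B_R}g\quad(r\le R).
\end{equation}

(b) \cite{C,Z,Rbook} For $\delta>0$ solutions are smooth. On a relatively compact ball, a $p$-harmonic function is the limit as $\delta\to0$ of solutions of \eqref{nondeg}, with uniform convergence of the functions and of their horizontal gradients.

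(c) \cite{CDG,J} The Poincar\'e inequality holds. Solutions of $\dv(B\nabla h)=0$, with $B$ bounded and uniformly elliptic, satisfy the usual local $L^\infty$--$L^2$, H\"older and Harnack estimates. The $L^\infty$--$L^2$ estimate also holds for nonnegative subsolutions, with bounded lower order coefficients.

(d) \cite{IM} For $1<p<2$, $p$-harmonic functions in the plane are of class $C^2$.

\smallskip
The next lemma follows at once from (a), (c) and \eqref{eqw}.

\begin{Lemma}\label{good}
Let $u$ be normalized, $x\in B_{5/4}$ and $\rho\le c\,g(x)^{1/\alpha_0}$. Then $B_{2\rho}(x)\subset B_{3/2}$, and $g(x)/2\le g\le2g(x)$ in $B_{2\rho}(x)$. For some $\alpha_1=\alpha_1(p)>0$ and all $r\le\rho$,
\[
\sup_{B_\rho(x)}|w|\le C\rho^{-2}\|w\|_{L^2(B_{2\rho}(x))},\qquad
\osc_{B_r(x)}w\le C(r/\rho)^{\alpha_1}\osc_{B_\rho(x)}w .
\]
If $v>0$ in $B_{2\rho}(x)$, then $\sup_{B_\rho(x)}v\le C\inf_{B_\rho(x)}v$.
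\end{Lemma}

\section{Weighted Inequalities}

In this section $u$ solves \eqref{nondeg} with $\delta>0$.

\begin{Lemma}\label{bochner}
With constants depending on $p$ and $a$,
\begin{align}
\dv(g^{a+1}A\nabla g)&\ge c\,g^a|H|^2-2g^{a+1}|\nabla w| &&\text{if }a>-1,\label{b1}\\
\dv(g^{a+1}A\nabla g)&\ge c\,g^a|H|^2-Cg^aw^2-2g^{a+1}|\nabla w| &&\text{if }a>-2.\label{b2}
\end{align}
\end{Lemma}

\begin{proof}
Let $\Theta=F_1\nabla F_2-F_2\nabla F_1$. At a given point rotate the frame so that $F=(|F|,0)$, and put $\ell=1+(p-2)|F|^2/g^2$. There $A=\mathrm{diag}(\ell,1)$, the equation reads $\ell H_{11}+H_{22}=0$, and
\[
g\nabla g=|F|(H_{11},H_{21}),\qquad \Theta=|F|(H_{12},H_{22}).
\]
Hence $gA\nabla g=(\Theta-wF)^\perp$. This identity does not depend on the rotation, so it holds everywhere. Direct differentiation gives
\[
\curl\Theta=2\det H+F\wedge\nabla w,\qquad \curl(wF)=w^2-F\wedge\nabla w .
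\]
Therefore
\[
\dv(g^{a+1}A\nabla g)=g^a\big(w^2-2\det H+aA\nabla g\cdot\nabla g-2F\wedge\nabla w\big).
\]
In the rotated frame, with $b=a|F|^2/g^2$,
\[
w^2-2\det H+aA\nabla g\cdot\nabla g=(2+b)\ell H_{11}^2+(1+b)H_{21}^2+H_{12}^2 .
\]
Since $b\geq\min\{a,0\}$, this proves \eqref{b1}. For \eqref{b2}, write the last two terms as $(2+b)H_{21}^2+2H_{21}w+w^2$ and use Young's inequality.
\end{proof}

\begin{Lemma}[Hardy inequality]\label{hardy}
Let $a>-1$ and $k>0$. If $\phi$ is Lipschitz, has compact support and vanishes outside $\{|w|\geq k\}$, then
\begin{equation}\label{H}
\int g^a|H|^2\phi^2\le C(p,a)\int g^{a+2}\big(|\nabla\phi|^2+k^{-2}\phi^2|\nabla w|^2\big).
\end{equation}
If $u$ is normalized, then
\begin{equation}\label{energy}
\int_{B_{3/2}}\big(|H|^2+|\nabla w|^2\big)\,d\mu\le C .
\end{equation}
\end{Lemma}

\begin{proof}
Multiply \eqref{b1} by $\phi^2$ and integrate by parts. For every compactly supported Lipschitz $\phi$ we get
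\begin{equation}\label{H0}
\int g^a|H|^2\phi^2\le C\int g^{a+2}|\nabla\phi|^2+C\int g^{a+1}|\nabla w|\phi^2 .
\end{equation}
On $\{|w|\geq k\}$ we have $g|\nabla w|\le 2k^{-1}g|\nabla w||H|$, and Young's inequality gives \eqref{H}.

Now take $a=p-2$ in \eqref{H0}, and let $\phi=\eta$ be a cut-off function between $B_{3/2}$ and $B_2$. Using $\int g^2d\mu\le C$ and then the Caccioppoli inequality for \eqref{eqw},
\[
\int\eta^2|H|^2d\mu\le C+C\Big(\int\eta^4|\nabla w|^2d\mu\Big)^{1/2},\qquad
\int\eta^4|\nabla w|^2d\mu\le C\int\eta^2|H|^2d\mu .
\]
This proves \eqref{energy}.
\end{proof}

The next inequality does not hold for general solutions of \eqref{eqw}. It uses the fact that the flux of $w$ is a vertical derivative.

\begin{Lemma}[Caccioppoli inequality on a band]\label{band}
For every interval $I$ and every $\eta\in C_0^\infty$ with $0\le\eta\le1$,
\[
\int_{\{w\in I\}}\eta^4|\nabla w|^2d\mu\le C\int_{\{w\in I\}}\Big(|\nabla\eta|^2|H|^2+\big(|\nabla\eta|^4+|\nabla^2\eta|^2\big)g^2\Big)d\mu .
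\]
\end{Lemma}

\begin{proof}
Let $\Phi$ be a primitive of $1_I$, and write $\zeta=\eta^4$, $S=S(F)$. Testing \eqref{eqw} with $\zeta\Phi(w)$ gives
\[
c\int_{\{w\in I\}}\zeta|\nabla w|^2d\mu\le-\int\Phi(w)\,TS\cdot\nabla\zeta .
\]
Since $\dv S=0$,
\[
TS\cdot\nabla\zeta=T(S\cdot\nabla\zeta)-S\cdot\nabla T\zeta=\curl\nabla(S\cdot\nabla\zeta)-\dv(S\,T\zeta).
\]
One horizontal integration by parts puts a derivative on $\Phi(w)$. So the right hand side above is at most
\[
C\int_{\{w\in I\}}|\nabla w|\big(|H||\nabla\zeta|+g|\nabla^2\zeta|\big)d\mu .
\]
Both $\nabla\zeta$ and $\nabla^2\zeta$ contain the factor $\eta^2$, and Young's inequality finishes the proof.
\end{proof}

\section{Main Estimates}

\begin{Prop}[Ascent]\label{ascent}
Let $0<\sigma<1$ and $\kappa=\sigma/8$. There are $\tau_0,C_0,L>0$, depending only on $p$ and $\sigma$, with $C_0\tau_0^\kappa\le1/8$ and with the following property. Let $u$ be normalized, and let
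\[
0<\tau_*\le\tau_0,\qquad e=C_0\tau_*^\kappa,\qquad k\geq\tau_*^{1-\sigma},\qquad x\in B_1,\qquad |w(x)|\geq2k .
\]
\begin{itemize}
\item[(i)] There is $x^*\in B_e(x)$ with $g(x^*)\geq\tau_*$ and $|w(x^*)-w(x)|\le ke$.
\item[(ii)] If $v>0$ in $B_e(x)$ and $v(x)\le k/4$, there is $x^*\in B_e(x)$ with $g(x^*)\geq\tau_*$ and
\[
g(x)^L\,v(x)\le v(x^*)\le(1+e)\,v(x).
\]
\end{itemize}
\end{Prop}

\begin{proof}
We first describe one move from a point $x_0\in B_{9/8}$ with $\tau=g(x_0)<\tau_*$. Put $s=\tau^\kappa$. Then
\begin{equation}\label{param}
\tau/k\le s^8=\tau^\sigma,\qquad ks\geq\tau .
\end{equation}
Let $N$ be a large integer and $s_i=s(1-\frac i{4N})$ for $0\le i\le2N$. Cut-off functions between consecutive balls $B_{s_i}(x_0)$ can be chosen with $s|\nabla\eta|+s^2|\nabla^2\eta|\le C_N$. We fix $N$ first and $\tau_0$ afterwards.

\medskip
{\bf Move 1.} \emph{If $|w(x_0)|\geq k$, there is $x_1\in B_s(x_0)$ with $g(x_1)\geq\tau/s$ and $|w(x_1)-w(x_0)|\le ks$.}

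Let
\[
E_i=B_{s_i}(x_0)\cap\{|w-w(x_0)|\le ks_i\},\qquad K_i=\int_{E_i}|H|^2d\mu ,
\]
and suppose that $g<\tau/s$ on $E_0$. On $E_0$ we have $|w|\geq k/2$, and so $g\le k\le4|H|$. Lemma \ref{band} gives
\[
\int_{E_{i+1}}|\nabla w|^2d\mu\le C_Ns^{-4}K_i .
\]
Let $\phi$ be the product of a cut-off function and a function of $w$, with $\phi=1$ on $E_{i+2}$, $\phi=0$ outside $E_{i+1}$ and $|\nabla\phi|\le C_Ns^{-1}(1+|\nabla w|/k)$. By \eqref{H} with $a=p-2$, and \eqref{param},
\[
K_{i+2}\le C_N\frac{\tau^2}{s^4}\int_{E_{i+1}}\Big(1+\frac{|\nabla w|^2}{k^2}\Big)d\mu\le C_N\frac{\tau^2}{k^2s^8}K_i\le C_N\tau^\sigma K_i .
\]
With \eqref{energy} this gives $K_{2N}\le C_N\tau^{\sigma N}$.

On the other hand, Lemma \ref{good} and \eqref{energy} give $|w|\le C\tau^{-C}$ in $B_\rho(x_0)$, where $\rho=c\tau^{1/\alpha_0}$. By the H\"older estimate in that lemma there is $L_0=L_0(p)$ such that $w$ oscillates by at most $\tau/2\le ks/2$ in $B_{\tau^{L_0}}(x_0)$. This ball lies in $E_{2N}$, so $K_{2N}\geq ck^2\tau^{p-2+4L_0}\geq c\tau^{p+4L_0}$. This is a contradiction if $\sigma N>p+4L_0$ and $\tau_0$ is small.

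\medskip
{\bf Move 2.} \emph{Suppose that $v>0$ in $B_s(x_0)$, that $v(x_0)\le k$, and that $|w|\geq k$ on $B_s(x_0)\cap\{v\le2v(x_0)\}$. Then, for some $L_1=L_1(p)$, there is $x_1\in B_s(x_0)$ with}
\[
g(x_1)\geq\tau/s,\qquad \tau^{L_1}\le v(x_1)/v(x_0)\le1+s .
\]

Put $h=v/v(x_0)$, and now let
\[
E_i=B_{s_i}(x_0)\cap\{h\le1+s_i\},\qquad m_i=\int_{E_i}h^{1/2}d\mu .
\]
Suppose that $g<\tau/s$ on $E_0\cap\{h\geq\tau^{L_1}\}$. By \eqref{energy}, $\mu(E_0)\le Ck^{-2}$. Testing \eqref{eqw} with $\eta^2(h^{-1/2}-b^{-1/2})_+$ gives, for every $b>0$,
\begin{equation}\label{moser}
\int_{\{h\le b\}}\eta^2h^{-3/2}|\nabla h|^2d\mu\le C\int_{\{h\le b\}}|\nabla\eta|^2h^{1/2}d\mu .
\end{equation}
Apply \eqref{H}, with $a=p-2$, to $\phi=\eta\chi(h)h^{1/4}$, where $\eta\chi(h)$ equals $1$ on $E_{i+2}$ and vanishes outside $E_{i+1}$. Since $|\nabla w|\le k|\nabla h|$, we get
\[
k^2m_{i+2}\le C_Ns^{-2}\int_{E_{i+1}}g^2\big(h^{1/2}+h^{-3/2}|\nabla h|^2\big)d\mu .
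\]
Where $h\geq\tau^{L_1}$ we use $g<\tau/s$ and \eqref{moser} with $b=1+s_i$. Elsewhere we use $g\le1$ and \eqref{moser} with $b=\tau^{L_1}$. By \eqref{param},
\[
m_{i+2}\le C_N\Big(\frac{\tau^2}{k^2s^6}\,m_i+\frac{\tau^{L_1/2}}{k^4s^4}\Big)\le C_N\big(\tau^\sigma m_i+\tau^{L_1/2-4}\big).
\]
Hence $m_{2N}\le C_N(\tau^{\sigma N-2}+\tau^{L_1/2-4})$. The Harnack and H\"older estimates of Lemma \ref{good} give $|h-1|\le s/2$ in $B_{\tau^{L_0}}(x_0)$, after increasing $L_0(p)$ if necessary. So $m_{2N}\geq c\tau^{p-2+4L_0}$. This is a contradiction if $N$ and $L_1$ are large and $\tau_0$ is small.

\medskip
{\bf Iteration.} Start at $x$ and repeat Move 1, for (i), or Move 2, for (ii), until $g\geq\tau_*$. Along the resulting points $x_n$ the values $g_n=g(x_n)$ satisfy $g_{n+1}\geq g_n^{1-\kappa}\geq2g_n$. So the process stops. Over the points from which a move is made,
\[
\sum g_n^\kappa\le\frac{\tau_*^\kappa}{1-2^{-\kappa}},\qquad \prod g_n\geq g(x)^{1/\kappa}.
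\]
If $C_0$ is large, all the balls used lie in $B_e(x)$, and the stated bounds hold at each stage, with $L=L_1/\kappa$. These bounds also preserve the hypotheses of the moves. In (i), $|w(x_n)|\geq2k-ke\geq k$. In (ii), $v(x_n)\le k/2$, and $0<v\le k$ implies $|w|\geq|w(x)|-k\geq k$.
\end{proof}

\begin{Cor}\label{bounded}
If $u$ is normalized, then $|w|\le C$ in $B_1$.
\end{Cor}

\begin{proof}
If $|w(x)|\geq2$, use (i) with $\sigma=1/2$, $k=1$ and $\tau_*=\tau_0$. Lemma \ref{good} and \eqref{energy} bound $|w(x^*)|$.
\end{proof}

If $|w|$ has a small size $M$, Proposition \ref{ascent} stops slightly below the level $g=M$. The next proposition continues the ascent from there.

\begin{Prop}\label{ascent2}
Let $p>2$, let $u$ be normalized, and let $|w|\le M<1$ in $B_1$. Suppose that, for some $C_1>0$ and $0<\beta\le1$,
\begin{equation}\label{small}
|B_{1/4}\cap\{g\le\tau\}|\le C_1\tau^\beta\qquad\text{for all }\tau\geq M^2 .
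\end{equation}
There are $\kappa_1\in(0,1)$ and $\tau_1,C_2>0$, depending only on $p,\beta,C_1$, with the following property. Let $\tau_*\le\tau_1$ and $e=C_2\tau_*^{\kappa_1}$. If $0<v\le2M$ in $B_1$, $B_e(x)\subset B_{1/4}$ and $g(x)\geq M^{1+\kappa_1}$, then there is $x^*\in B_e(x)$ with
\[
g(x^*)\geq\tau_*,\qquad v(x^*)\le2v(x).
\]
\end{Prop}

\begin{proof}
Let $\gamma=(p-2)/2$ and define $\kappa_1$ by $\kappa_1(4+4/\gamma)=\beta/2$. Suppose that $M^{1+\kappa_1}\le\tau=g(x_0)<\tau_1$, and put $s=\tau^{\kappa_1}$. We claim that, if $B_s(x_0)\subset B_{1/4}$, there is $x_1\in B_s(x_0)$ with $g(x_1)\geq2\tau$ and $v(x_1)\le(1+s)v(x_0)$. The proposition follows by iterating this move as before.

Let
\[
\phi=\big(1+s-v/v(x_0)\big)_+\le2,\qquad f=g^\gamma\phi .
\]
If the claim fails, then $g<2\tau$ on $B_s(x_0)\cap\{\phi>0\}$. On $\{\phi>0\}$ we have $\dv(g^{2\gamma}A\nabla\phi)=0$. Hence, by \eqref{b2} with $a=\gamma-2$,
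\[
\dv(A\nabla f)=\phi\dv(A\nabla g^\gamma)\geq f\Big(c\frac{|H|^2}{g^2}-C\frac{M^2}{g^2}-C\frac{|\nabla w|}g\Big).
\]
There $|\nabla w|\le2M|\nabla\phi|$ and $f|\nabla\phi|\le2|\nabla f|+2\gamma f|H|/g$. Young's inequality gives
\[
\dv(A\nabla f)\geq-C\frac Mg|\nabla f|-C\frac{M^2}{g^2}f .
\]
The lower bound for $\tau$ implies $M/\tau\le1/s$. On $\{f>s^2\tau^\gamma\}$ we have $g\geq cs^{2/\gamma}\tau$, so there $M/g\le C/\rho$ with $\rho=s^{1+2/\gamma}$. Thus $h=\max\{f,s^2\tau^\gamma\}$ satisfies weakly
\[
\dv(A\nabla h)\geq-C\rho^{-1}|\nabla h|-C\rho^{-2}h\quad\text{in }B_\rho(x_0).
\]
In this ball $f\le C\tau^\gamma$, and $f=0$ outside $\{g\le2\tau\}$. The $L^\infty$--$L^2$ estimate and \eqref{small} yield
\[
s\tau^\gamma=h(x_0)\le C\tau^\gamma\big(s^2+\tau^{\beta/2}\rho^{-2}\big)=2Cs^2\tau^\gamma .
\]
This is false if $\tau_1$ is small.
\end{proof}

\section{Oscillation Estimate}

For a normalized solution we write
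\[
M=\sup_{B_1}|w|,\qquad \omega=\osc_{B_1}w,\qquad v_+=\sup_{B_1}w-w,\qquad v_-=w-\inf_{B_1}w .
\]
We may assume $\omega>0$. Then $v_\pm>0$ in $B_1$ by Harnack's inequality, and $v_++v_-=\omega$. If one of $v_\pm$ is at least $c\omega$ on a ball, then the oscillation of $w$ on that ball is at most $(1-c)\omega$. We distinguish two cases according to the size of $M$.

\begin{Prop}\label{large}
Let $M_0>0$. There are $c>0$ and $\Lambda\geq0$, depending only on $p$ and $M_0$, such that every normalized solution with $M\geq M_0$ satisfies
\[
\osc_{B_{1/4}}w\le\big(1-c(\omega/M)^\Lambda\big)\,\omega .
\]
If $p<3$, one can take $\Lambda=0$.
\end{Prop}

\begin{proof}
In this proof constants may depend on $M_0$. By Corollary \ref{bounded}, $M\le C$. Replacing $u$ by $-u$ if necessary, we assume $M=\sup_{B_1}w$. We use Proposition \ref{ascent} with $\sigma=1/2$, $k=M_0/4$ and $\tau_*=\min\{\tau_0,k^2\}$.

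\medskip
{\bf All $p$.} Let $v=v_+$, and let $\underline v$ and $\overline v$ be its infimum and supremum over $B_{1/4}$. We show that $\underline v\geq c\,\overline v^{\,\Lambda}$ for some $\Lambda\geq1$. This suffices: either $\overline v\le\omega/2$, and the oscillation is halved, or $\underline v\geq c\,\omega^\Lambda$.

Let $b_0$ be a small constant, and let $\underline v<b<\min\{\overline v,b_0\}$. Choose $x\in B_{1/4}$ with $v(x)=b$. Part (i) of Proposition \ref{ascent}, with $b^{2/\kappa}$ in place of $\tau_*$, gives a point where $g\geq b^{2/\kappa}$ and $|v-b|\le b/2$. Part (ii), applied at that point, gives a point $x_b$ of the set
\[
\mathcal G=B_{1/2}\cap\{g\geq\tau_*\}\qquad\text{with}\qquad b^{\Lambda_1}\le v(x_b)\le2b,
\]
where $\Lambda_1=2+2L/\kappa$.

By Lemma \ref{good}, $\mathcal G$ is covered by a bounded number $N$ of balls, on each of which $\sup v\le C_*\inf v$. Put $b_1=\frac12\min\{\overline v,b_0\}$ and $b_{n+1}=b_n^{\Lambda_1}/(4C_*)$. If $b_{N+1}>\underline v$, then $x_{b_1},\dots,x_{b_{N+1}}$ are defined and no two of them lie in the same ball. This is impossible. Hence $\underline v\geq b_{N+1}\geq c\,\overline v^{\,\Lambda}$ with $\Lambda=\Lambda_1^N$.

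\medskip
{\bf The range $p<3$.} By the first part we may assume that $\omega\le M/20$. We may also assume that $\omega\le M_0/20$, since $M\le C$. Then $w\geq M_0/2$ in $B_1$, and \eqref{energy} gives $\mu(B_1)\le C$. Moreover
\begin{equation}\label{integrable}
\int_{B_{3/4}}g^{2-p}\le C .
\end{equation}
For $p<2$ this is trivial. For $2<p<3$ it follows from \eqref{H} with $a=2-p>-1$ and from \eqref{energy}, because $g^{4-p}\le g^{p-2}$.

Let $v$ be either of $v_\pm$. Testing \eqref{eqw} with $\eta^2/v$ gives $\int_{B_{3/4}}|\nabla\log v|^2d\mu\le C$. By \eqref{integrable} and the Cauchy--Schwarz inequality, $\int_{B_{3/4}}|\nabla\log v|\le C$. The Poincar\'e inequality then gives a number $m$ with $\int_{B_{5/8}}|\log v-m|\le C$. Each point of $\mathcal G$ is the center of a ball of fixed radius on which Harnack's inequality holds. Hence $|\log v-m|\le C$ on $\mathcal G$.

Part (ii) of Proposition \ref{ascent} applies at every point of $B_{1/4}$. It shows that $\mathcal G\neq\emptyset$ and that
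\[
\inf_{B_{1/4}}v\geq\tfrac12\inf_{\mathcal G}v\geq c\sup_{\mathcal G}v .
\]
For one of $v_\pm$ the last supremum is at least $\omega/2$.
\end{proof}

\begin{Prop}\label{planar}
There are $M_0,\lambda_0,c>0$, depending only on $p$, such that for every normalized solution with $M\le M_0$ there is $\lambda\in[\lambda_0,1/4]$ for which
\begin{equation}\label{alt}
\text{either}\qquad\sup_{B_{2\lambda}}g\le\lambda/2\qquad\text{or}\qquad\osc_{B_\lambda}w\le(1-c)\,\omega .
\end{equation}
\end{Prop}

\begin{proof}
It is enough to consider normalized solutions $u_j$ with $M_j\to0$, and to find $\lambda,c>0$ such that \eqref{alt} holds along a subsequence. Assume $u_j(0)=0$. By \eqref{known} we may assume that $u_j$, $F_j$ and $g_j$ converge locally uniformly.

If $\lim g_j(0)>0$, the second alternative follows from Lemma \ref{good}. Otherwise $\delta_j\to0$, and in $B_1$ the limit of $u_j$ is a planar $p$-harmonic function $U(z)$ with $DU(0)=0$. If $|DU(z)|=o(|z|)$ as $z\to0$, the first alternative holds for a small $\lambda$ and all large $j$.

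This always happens when $p<2$. Indeed, $U$ is then $C^2$, so its second order Taylor polynomial at $0$ is $p$-harmonic, being a limit of rescalings of $U$. If its Hessian had eigenvalues $l_1\neq0$ and $l_2$, the equation on the two principal axes would give $(p-1)l_1+l_2=0$ and $l_1+(p-1)l_2=0$. This is impossible for $p\ne2$.

From now on $p>2$ and $DU\not\equiv0$ near $0$. Constants may depend on the sequence, but not on $j$.

\medskip
{\bf Step 1.} \emph{Condition \eqref{small} holds with $M=M_j$ for large $j$, with $C_1$ and $\beta$ independent of $j$.}

Let $\Delta=\{|z|<1/2\}$ and $u^0_j(z)=u_j(z,0)$. Compare the difference quotients of $u_j$ along $X_i$, with step $M_j^{1/2}$, at $(z,t)\in B_{1/2}$ and at $(z,0)$. They differ by at most $2M_j^{1/2}$. By \eqref{known} they approximate $X_iu_j$ within $CM_j^{\alpha_0/2}$. Hence
\[
|F_j(z,t)-Du_j^0(z)|\le CM_j^{\alpha_0/2}\quad\text{in }B_{1/2}.
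\]
Test the equation with $\psi(z)\chi(t)$, where $\int\chi=1$, and use $\int\chi'=0$. We obtain
\[
\Big|\int_\Delta S_j(Du_j^0)\cdot D\psi\Big|\le CM_j^{\alpha_0/2}\|\psi\|_{W^{1,1}(\Delta)}\qquad\text{for }\psi\in W^{1,p}_0(\Delta).
\]
Let $U_j$ solve the planar equation $\dv S_j(DU_j)=0$ in $\Delta$, with boundary values $u_j^0$. Taking $\psi=u_j^0-U_j$ and using the monotonicity of $S_j$, we find
\begin{equation}\label{close}
\|F_j-DU_j\|_{L^p(B_{1/2})}\le CM_j^{\beta_0},\qquad \beta_0=\frac{\alpha_0}{2(p-1)} .
\end{equation}

The equation for $U_j$ gives $|D^2U_j|^2\le-C\det D^2U_j$. So $f_j=\partial_1U_j-i\partial_2U_j$ is $K(p)$-quasiregular, as in \cite{BI}. By \eqref{close} and \eqref{known}, $f_j$ converges locally uniformly in $\Delta$ to $f=\partial_1U-i\partial_2U\not\equiv0$.

On $\{|z|<3/8\}$ use the Sto\"{\i}low factorization $f_j=h_j\circ\psi_j$, with $h_j$ holomorphic and $\psi_j$ a $K$-quasiconformal self-map fixing $0$. By Mori's theorem the maps $\psi_j^{\pm1}$ are uniformly H\"older continuous (see \cite{AIM} for these facts). Along a subsequence $\psi_j$ converges to a homeomorphism, and $h_j$ to a holomorphic function that is not identically zero. In particular $f$ has isolated zeros. By Hurwitz's theorem there are $N$ and nonempty sets $Z_j$, each with at most $N$ points, such that $|f_j(z)|\geq c\,\mathrm{dist}(z,Z_j)^N$ for $|z|\le1/4$.

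If $g_j\le\tau\le l$ at a point, then $|DU_j|\le2l$ or $|F_j-DU_j|\geq l$ there. Thus
\[
|B_{1/4}\cap\{g_j\le\tau\}|\le Cl^{2/N}+C\big(M_j^{\beta_0}/l\big)^p .
\]
For $M_j^2\le\tau\le1$, the choice $l=\tau^{\beta_0/4}$ proves \eqref{small}.

\medskip
{\bf Step 2.} Fix $r_0<1/8$ such that $DU\neq0$ for $0<|z|\le2r_0$. Fix $\tau_*$ in Proposition \ref{ascent2} so that $e\le r_0/2$. Then choose $r_1<r_0/8$ such that, for large $j$,
\[
B_{r_0}\cap\{g_j\geq\tau_*\}\subset\mathcal A:=\overline{B_{r_0}}\cap\{|z|\geq r_1\}.
\]
The set $\mathcal A$ is compact and connected, and $g_j\geq c$ near it. We now drop the index $j$. By Harnack's inequality one of $v_\pm$, call it $v$, satisfies $v\geq2c_1\omega$ on $\mathcal A$. Proposition \ref{ascent2} then gives
\begin{equation}\label{outside}
v\geq c_1\omega\qquad\text{on }B_{r_0/2}\cap\{g\geq M^{1+\kappa_1}\}.
\end{equation}

\medskip
{\bf Step 3.} \emph{For large $j$ we have $v\geq c_1\omega/4$ in $B_{r_0/4}$.} This is the second alternative in \eqref{alt}.

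Choose $\sigma$ with $(1+\kappa_1)(1-\sigma)>1$. We use Proposition \ref{ascent} with the threshold $M^{1+\kappa_1}$. For large $j$ every $k\geq cM$ is then admissible, and $e<r_0/4$.

{\bf Case 1: $\omega\le M/10$.} Part (ii), with $k=2M/5$, applies at every $x\in B_{r_0/4}$. With \eqref{outside} it gives $v(x)\geq c_1\omega/2$.

{\bf Case 2: $\omega>M/10$.} Suppose that $v<c_1\omega/4$ somewhere in $B_{r_0/4}$. Since this ball meets $\mathcal A$, the function $v$ takes in it every value in $[c_1\omega/4,\,c_1\omega/2]$. At one of these points $|w|\geq c_1\omega/8$. Part (i), with $k=c_1\omega/16$, gives a point of $B_{r_0/2}$ where $g\geq M^{1+\kappa_1}$ and $v\le c_1\omega/2+k<c_1\omega$. This contradicts \eqref{outside}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be normalized. Put
\[
G(r)=r^{-1}\sup_{B_{2r}}g,\qquad \omega(r)=\osc_{B_r}w .
\]
After rescaling, Corollary \ref{bounded} gives $\sup_{B_r}|w|\le CG(r)$ for $r\le1$. Apply Propositions \ref{large} and \ref{planar} to the rescaled solutions, noting that the ratio $\omega/M$ is scale invariant and that $|w|\le C$ in $B_1$. We obtain radii $r_0=1$, $r_{n+1}/r_n\in[\lambda_0,1/4]$, such that each step is of one of two kinds:
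\begin{itemize}
\item[(I)] $G(r_{n+1})\le G(r_n)/2$;
\item[(II)] $\omega(r_{n+1})\le\big(1-c\,\omega(r_n)^\Lambda\big)\omega(r_n)$ and $G(r_{n+1})\le G(r_n)/\lambda_0$.
\end{itemize}
Here $\Lambda=0$ if $p<3$.

Suppose that $n_1$ of the first $n$ steps are of kind (I) and $n_2=n-n_1$ are of kind (II). Put $\eps=\omega(r_n)$. Since $\omega$ is nondecreasing in $r$,
\[
\eps\le C\exp(-c\,\eps^\Lambda n_2),\qquad \eps\le CG(r_n)\le C\,2^{-n_1}\lambda_0^{-n_2}.
\]
The first inequality bounds $n_2$, and the second then bounds $n_1$. We get $n\le C\eps^{-\Lambda}\log(C/\eps)$. If $r_{n+1}<r\le r_n$, then $\log(1/r)\le C(n+1)$ and $\omega(r)\le\eps$. Therefore, for $r\le1/2$,
\[
\omega(r)\le Cr^\alpha\quad\text{if }\Lambda=0,\qquad\qquad \omega(r)\le C\big(\log(1/r)\big)^{-1/(\Lambda+1)}\quad\text{in general}.
\]

These bounds, and that of Corollary \ref{bounded}, do not depend on $\delta$. So for the approximations $u_\delta$ in (b), the functions $Tu_\delta$ are locally bounded and equicontinuous. Hence they converge locally uniformly to $Tu$, and \eqref{modulus} follows by scaling. Finally, $\partial_{x_1}u=X_1u+\frac{x_2}2Tu$ and $\partial_{x_2}u=X_2u-\frac{x_1}2Tu$.
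\end{proof}

\section{Optimality for $p\geq3$}

In this section $p\geq3$ and $\delta=0$. Put $y=x_1$ and $q=t+\frac12x_1x_2$. For a function $u(y,q)$ we have $F=(u_y,yu_q)$ and $w=u_q$. Minimizers of $\int(u_y^2+y^2u_q^2)^{p/2}\,dy\,dq$ are therefore $p$-harmonic on $\heis$. The linearization of the equation at $u=q$ is, up to the factor $|y|^{p-2}$,
\[
L_0=\partial_y^2+\frac{p-2}y\,\partial_y+(p-1)y^2\partial_q^2 .
\]
As before, $\omega(r)=\osc_{B_r}w$.

\begin{Lemma}\label{family}
For small $\eps>0$ there is a solution $u_\eps(y,q)$ in $(-1,1)^2$ such that
\begin{equation}\label{two}
|u_\eps-q|\le\eps|q|,\qquad |u_\eps-(1\pm\eps)q|\le C\Phi_\eps|y|^{2-p}\quad\text{for }\pm y>0,
\end{equation}
where $\Phi_\eps=o(\eps)$ and $\Phi_\eps\le C\eps^{(p-1)/2}$.
\end{Lemma}

\begin{proof}
For $b\in[\frac12,2]$ and small $\Phi>0$, define $V$ on $[0,1]$ by
\[
V(1)=0,\qquad V'<0,\qquad (b^2y^2+V'^2)^{\frac{p-2}2}|V'|=\Phi .
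\]
The functions $bq+V(|y|)$ and $bq-V(|y|)$ solve the equation for $y\neq0$. With $y_0=\Phi^{1/(p-1)}$, we have $|V'|\le\min\{y_0,\,C\Phi y^{2-p}\}$. Hence $|V'|\geq c\Phi y^{2-p}$ for $y\geq y_0$, and
\[
V(0)\geq c\,\Phi\int_{y_0}^1y^{2-p}dy .
\]
Since $p\geq3$, this gives $V(0)/\Phi\to\infty$ as $\Phi\to0$, and also $V(0)\geq cy_0^2$.

Let $V_\pm$ be the profile with $b=1\pm\eps$ and $V_\pm(0)=2\eps$. Let $\Phi_\eps$ be the larger of the two corresponding values of $\Phi$. Define $u_\eps$ as the minimizer with the Lipschitz boundary values
\[
q\,\Big(1\pm\big(\eps-\tfrac12V_\pm(|y|)\big)\Big)\qquad\text{for }\pm y\geq0 .
\]
By uniqueness $u_\eps$ is odd in $q$. Comparison with $(1\pm\eps)q$ in $\{q>0\}$ gives the first inequality in \eqref{two}. In particular $|u_\eps-(1\pm\eps)q|\le2\eps$ on $\{y=0\}$. Comparison in each half $\{\pm y>0\}$ now gives $|u_\eps-(1\pm\eps)q|\le V_\pm(|y|)$ there, and this implies the second inequality.
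\end{proof}

Let $\mathcal C_\eps$ be the class of solutions $u(y,q)$ in $B_4$ with $|u-q|\le\eps|q|$. It is invariant under the rescalings $u\mapsto r^{-2}u(ry,r^2q)$ with $r\le1$. The rescalings of $u_\eps$ with $r\le1/8$ belong to it.

By the Caccioppoli inequality, \eqref{known}, Theorem \ref{main} and compactness, there is $\eps_0>0$ such that $g\le C$ and $|w-1|\le1/50$ in $B_2$ for all $u\in\mathcal C_{\eps_0}$. Apply Proposition \ref{ascent}(ii), with $\sigma=1/2$, to a fixed multiple of the approximations of $u$, and let $\delta\to0$. For small $\tau$, $e=C\tau^\kappa$ and $B_{2e}(x)\subset B_r\subset B_1$, we get points $x^\pm\in\overline{B_e(x)}$ with
\begin{equation}\label{star}
g(x^\pm)\geq\tau,\qquad w(x^-)-e\,\omega(r)\le w(x)\le w(x^+)+e\,\omega(r).
\end{equation}

\begin{Lemma}\label{linear}
If $u\in\mathcal C_\eps$ and $\eps\le\eps_0$, then $|w-1|\le C\eps$ in $B_{1/2}$.
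\end{Lemma}

\begin{proof}
Let $m(r)=\sup_{B_r}|w-1|$ and $1/2\le r'<r\le1$. Given $x\in B_{r'}$, use \eqref{star} with $\tau=c(r-r')^{1/\kappa}$. By Lemma \ref{good}, $w$ oscillates by at most $m(r)/4$ on a vertical segment of length $c(r-r')^C$ through $x^\pm$. The mean of $w-1$ on that segment is $O(\eps(r-r')^{-C})$. Hence
\[
m(r')\le\tfrac12m(r)+C\eps(r-r')^{-C}.
\]
The standard iteration \cite[Lemma 6.1]{G} concludes the proof.
\end{proof}

\begin{Lemma}\label{jump}
There are $C_3,\beta>0$, depending only on $p$, with the following property. If $u_j\in\mathcal C_{\eps_0}$ and $0<\omega_j(1)\to0$, then there are a subsequence and a number $J\geq0$ such that
\[
J\le\liminf_j\frac{\omega_j(r)}{\omega_j(1)}\le\limsup_j\frac{\omega_j(r)}{\omega_j(1)}\le J+C_3r^\beta\qquad\text{for all }r\le\tfrac14 .
\]
\end{Lemma}

\begin{proof}
Since $u_j=0$ on $\{q=0\}$, a subsequence converges in $C^1(\overline{B_1})$ to $bq$, with $|b-1|\le1/50$. By \eqref{eqw} and Lemma \ref{good}, a further subsequence of $W_j=(w_j-\inf_{B_1}w_j)/\omega_j(1)$ converges locally uniformly in $B_1\setminus\{y=0\}$. The limit satisfies $L_0W=0$ and $0\le W\le1$.

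We show that the oscillation of $W$ decays on each side of $\{y=0\}$. Replacing $W$ by $1-W$ if necessary, Harnack's inequality gives $W\geq c$ on $\{y=\frac12,\ |q|\le\frac12\}$. The function $\psi=\frac18+\frac12y^4-q^2$ satisfies $L_0\psi\geq0$ and is negative for $|q|=\frac12$, $y\le\frac12$. Also $L_0\log(1/y)\le0$, because $p\geq3$. By the maximum principle,
\[
W\geq c\psi-\eta\log(1/y)\qquad\text{in }\{0<y<\tfrac12,\ |q|<\tfrac12\},\quad\text{for every }\eta>0 .
\]
So $W\geq c/16$ for $0<y<\frac12$ and $|q|<\frac14$. By scaling and iteration, and by symmetry in $y$, there are numbers $W_\pm$ with $|W-W_\pm|\le Cr^\beta$ in $B_r\cap\{\pm y>0\}$.

Put $J=|W_+-W_-|$. The lower bound is clear. For large $j$, $B_1\cap\{g_j\geq\tau\}\subset\{|y|\geq\tau/2\}$. The upper bound therefore follows from \eqref{star}, letting first $j\to\infty$ and then $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
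{\bf Failure of H\"older continuity.} Fix $\lambda\le1/4$ with $C_3\lambda^\beta\le1/8$. There is $\eps_1\le\eps_0$ such that, for $u\in\mathcal C_{\eps_1}$,
\begin{equation}\label{persist}
\omega(\lambda)\geq\tfrac12\omega(1)>0\quad\Longrightarrow\quad\omega(\lambda^2)\geq\tfrac12\omega(\lambda).
\end{equation}
Otherwise we could apply Lemma \ref{jump} to a sequence of counterexamples with $\eps\to0$. We may assume that $\omega_j(\lambda)/\omega_j(1)\to l\geq1/2$. Then $J\geq l-\frac18\geq\frac34l$, and the conclusion of \eqref{persist} holds for large $j$, a contradiction.

Let $r_n=\lambda^n/16$ and consider $u_\eps$. Lemma \ref{linear} gives $\omega(r_0)\le C\eps$. Choose $N$ with $2^{-N}C<1$. By \eqref{two}, the means of $w$ over fixed vertical segments on the two sides of $\{y=0\}$ are $1\pm\eps+o(\eps)$. So we can fix $\eps\le\eps_1$ such that $\omega(r_N)\geq\eps$ and $w>0$ in $B_{r_0}$. Then $\omega(r_{n+1})\geq\frac12\omega(r_n)>0$ for some $n<N$. By \eqref{persist} and scaling, the same is true for all larger $n$.

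Since $w$ is continuous, $\omega(r_n)\to0$. So Lemma \ref{jump} applies to every subsequence of the rescalings of this single solution by $r_n$, and it gives $J\geq3/8$. Consequently, for each fixed $i$, we have $\omega(r_{n+i})\geq\frac14\omega(r_n)$ for all large $n$. As $i$ is arbitrary, $r^{-\alpha}\omega(r)\to\infty$ for every $\alpha>0$.

\medskip
{\bf The logarithmic rate.} Let $p>3$ and $0<\nu<p-3$. For $y>0$ put
\[
\rho=\Big(y^4+\frac{4q^2}{p-1}\Big)^{1/4},\qquad \Psi=(\rho/y)^\nu+K\log(1/\rho).
\]
A computation gives
\[
L_0\log\frac1\rho=-(p-1)\frac{y^2}{\rho^4},\qquad
L_0\Big(\frac\rho y\Big)^\nu\le\Big(\frac\rho y\Big)^\nu\Big(-\frac{\nu(p-3-\nu)}{y^2}+C\frac{y^2}{\rho^4}\Big).
\]
Hence $L_0\Psi\le-c(\rho/y)^\nu y^{-2}$ for a large constant $K$. Moreover $(y\partial_y)^i(y^2\partial_q)^j\Psi=O((\rho/y)^\nu)$ for $1\le i+j\le2$.

Let $\theta=\eps^\gamma$, with $\gamma=\gamma(p)>0$ so small that $\eps\theta^{-2}\to0$ and $\Phi_\eps\theta^{-p}=o(\eps)$. Let
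\[
\mathcal D=\{y>\theta\rho,\ \rho<1/100\}.
\]
For $(y_0,q_0)\in\overline{\mathcal D}\setminus\{0\}$, the solution $y_0^{-2}\big(u_\eps(y_0y,q_0+y_0^2q)-q_0\big)$ is within $C\eps\theta^{-2}$ of $q$ near $(1,0)$. By Theorem \ref{main} it is close to $q$ in $C^1$. Its equation is therefore uniformly elliptic there, and by Schauder theory it is smooth and close to $q$ in $C^2$. Thus $w$ satisfies $\mathcal Lw=0$ in $\mathcal D$, where $y^2(\mathcal L-L_0)$ is a combination of the operators $(y\partial_y)^i(y^2\partial_q)^j$, $1\le i+j\le2$, with coefficients tending uniformly to $0$ as $\eps\to0$. So $\mathcal L\Psi<0$ in $\mathcal D$ for small $\eps$.

On the part of $\partial\mathcal D$ where $\rho=1/100$, the second inequality in \eqref{two} and the Schauder estimate for the difference of two solutions give $|w-1-\eps|\le C\Phi_\eps\theta^{-p}\le\eps/4$. Where $y=\theta\rho$ we have $w\geq1-C\eps$ by Lemma \ref{linear}, and $\theta^\nu\Psi\geq1$. At the origin $\Psi\to\infty$. The maximum principle gives
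\[
w\geq1+\tfrac34\eps-C\eps\theta^\nu\Psi\qquad\text{in }\mathcal D .
\]
Define $r$ by $\log(1/r)=c\,\theta^{-\nu}$, with $c$ small. Then $w(r,0)\geq1+\eps/2$ for small $\eps$. In the same way $w(-r,0)\le1-\eps/2$. Hence
\[
\osc_{B_{2r}}Tu_\eps\geq\eps=c\big(\log(1/r)\big)^{-1/(\gamma\nu)},
\]
while $\hor u_\eps$ is bounded in $B_{1/4}$ uniformly in $\eps$. So \eqref{modulus} fails for $\alpha>1/(\gamma\nu)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{BI} B. Bojarski and T. Iwaniec, \emph{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. 19 (1987), 25--38.

\bibitem{C} L. Capogna, \emph{Regularity of quasi-linear equations in the Heisenberg group}, Comm. Pure Appl. Math. 50 (1997), 867--889.

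\bibitem{CCLO} L. Capogna, G. Citti, E. Le Donne and A. Ottazzi, \emph{Conformality and $Q$-harmonicity in sub-Riemannian manifolds}, arXiv:1603.05548.

\bibitem{CDG} L. Capogna, D. Danielli and N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations 18 (1993), 1765--1794.

\bibitem{CM} G. Citti and S. Mukherjee, \emph{Regularity of quasi-linear equations with H\"ormander vector fields of step two}, arXiv:2110.04377.

\bibitem{DS} L. Damascelli and B. Sciunzi, \emph{Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations}, J. Differential Equations 206 (2004), 483--515.

\bibitem{D} A. Domokos, \emph{Differentiability of solutions for the non-degenerate $p$-Laplacian in the Heisenberg group}, J. Differential Equations 204 (2004), 439--470.

\bibitem{DM} A. Domokos and J. J. Manfredi, \emph{$C^{1,\alpha}$-regularity for $p$-harmonic functions in the Heisenberg group for $p$ near $2$}, Contemp. Math. 370 (2005), 17--23.

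\bibitem{FP} M. Fogagnolo and A. Pinamonti, \emph{Strict starshapedness of solutions to the horizontal $p$-Laplacian in the Heisenberg group}, arXiv:2011.04455.

\bibitem{G} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{H} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967), 147--171.

\bibitem{IM} T. Iwaniec and J. J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana 5 (1989), 1--19.

\bibitem{J} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986), 503--523.

\bibitem{MM} J. J. Manfredi and G. Mingione, \emph{Regularity results for quasilinear elliptic equations in the Heisenberg group}, Math. Ann. 339 (2007), 485--544.

\bibitem{MZZ} G. Mingione, A. Zatorska-Goldstein and X. Zhong, \emph{Gradient regularity for elliptic equations in the Heisenberg group}, Adv. Math. 222 (2009), 62--129.

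\bibitem{MZ} S. Mukherjee and X. Zhong, \emph{$C^{1,\alpha}$-regularity for variational problems in the Heisenberg group}, Anal. PDE 14 (2021), 567--594.

\bibitem{Rbook} D. Ricciotti, \emph{$p$-Laplace Equation in the Heisenberg Group: Regularity of Solutions}, SpringerBriefs in Mathematics, Springer, 2015.

\bibitem{R} D. Ricciotti, \emph{On the $C^{1,\alpha}$ regularity of $p$-harmonic functions in the Heisenberg group}, Proc. Amer. Math. Soc. 146 (2018), 2937--2952.

\bibitem{Z} X. Zhong, \emph{Regularity for variational problems in the Heisenberg group}, arXiv:1711.03284.

\end{thebibliography}

\end{document}
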